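\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\vareps{\varepsilon}
\def\bxi{\bar\xi}
\def\wh{\widehat}
\def\Dom{\mathrm{Dom}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}

\begin{document}

\title{Quenched Invariance Principle for the Tagged Particle in Asymmetric Exclusion, in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a tagged particle in a finite range exclusion process on $\Z^d$, in equilibrium, scales to a nondegenerate Brownian motion. This holds for every irreducible jump law other than the one-dimensional nearest neighbour one. It settles the case of non-zero mean in $d=1,2$, where the $H_{-1}$-condition fails. The limit theorem holds for almost every initial configuration, with an explicit random centring in $d=1$. No sector condition is used.

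\medskip\noindent
{\sc MSC2020: 60F17, 60K35, 60K37}

\medskip\noindent
{\sc Key words and phrases:} tagged particle, asymmetric exclusion, doubly stochastic random environment, quenched invariance principle.
\end{abstract}

\section{Introduction}

Let $p:\Z^d\to[0,\infty)$ be finitely supported, with $p(0)=0$. Write $|\cdot|$ for the maximum norm and put
\[
\cE:=\{z: p(z)+p(-z)>0\},\qquad m:=\sum_z zp(z),\qquad r_0:=\max_{z\in\cE}|z|.
\]
Our only assumption is that
\begin{align}
\label{irr}
\cE\text{ generates }\Z^d\text{ and has more than two elements.}
\end{align}
The second requirement just rules out nearest neighbour jumps in $d=1$. In $d=1$ we orient the line so that $m\ge0$.

In the \emph{exclusion process} $t\mapsto\eta(t)\in\{0,1\}^{\Z^d}$ a particle jumps from $x$ to $x+z$ at rate
\[
c_{x,z}(\eta):=p(z)\,\eta_x(1-\eta_{x+z}).
\]
We identify $\eta$ with the set of occupied sites and write $(\tau_y\eta)_x=\eta_{x+y}$. Fix $\rho\in(0,1)$. The Bernoulli product measure $\nu$ of density $\rho$ is stationary. Let $\mu:=\nu(\,\cdot\mid\eta_0=1)$. We denote by $\bP_\eta,\bE_\eta$ the \emph{quenched} law and expectation, with the initial configuration $\eta$ fixed, and by $\bP_\nu$, $\bP_\mu$ the \emph{annealed} laws.

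For $y\in\eta(0)$ let $X^y(t)$ be the position of the particle which started at $y$, and let $\xi^y(t):=\tau_{X^y(t)}\eta(t)$ be the environment it sees. The \emph{tagged particle} is the one with $y=0$, and for it we drop the superscript. The motion is doubly stochastic in the following sense:
\begin{align}
\label{bij}
y\mapsto X^y(t)\text{ is a bijection from }\eta(0)\text{ onto }\eta(t).
\end{align}

Next we introduce the martingales attached to a particle. A \emph{field} is a family $h=(h_{x,z}(\xi))$ of functions on $\{\xi_0=1\}$, indexed by $x\in\Z^d$ and by $z$ with $p(z)>0$. Set
\[
\Gamma_h:=\sum_{x,z}c_{x,z}h_{x,z}^2,\qquad \|h\|^2:=\int\Gamma_h\,d\mu,\qquad \cG:=\{h:\|h\|<\infty\}.
\]
Let $J_{u,z}(t)$ be the number of jumps from $u$ to $u+z$ up to time $t$, minus its compensator $\int_0^tc_{u,z}(\eta(s))ds$. For $h\in\cG$,
\[
M^{h,y}(t):=\sum_{u,z}\int_0^t h_{u-X^y(s-),z}(\xi^y(s-))\,dJ_{u,z}(s)
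\]
is a martingale with bracket $\int_0^t\Gamma_h(\xi^y(s))ds$. The gradient of a function $g$ is the field
\[
(\nabla g)_{x,z}:=g(\xi^{x,x+z})-g(\xi)\quad(x\ne0),\qquad
(\nabla g)_{0,z}:=g(\tau_z\xi^{0,z})-g(\xi),
\]
where $\xi^{u,u'}$ is $\xi$ with the values at $u$ and $u'$ exchanged.

We use three standard facts, for which see \cite[Part III]{liggett} and \cite[Chapters 2 and 6]{klo}.
\begin{enumerate}[(S1)]
\item
Under $\bP_\mu$ the Markov process $\xi(t)$ is stationary and ergodic. Local functions form a core for its generator $L$ in $\cL^2(\mu)$. For $g\in\Dom L$ we have $\|\nabla g\|^2=2(g,-Lg)$ and
\[
g(\xi(t))-g(\xi(0))=\int_0^tLg(\xi(s))ds+M^{\nabla g}(t).
\]
\item
The time reversal of the system under $\bP_\nu$, and that of the environment process under $\bP_\mu$, are the same processes with $p(z)$ replaced by $p^*(z):=p(-z)$.
\item
If $f\in\cL^2(\mu)$ satisfies the \emph{$H_{-1}$-condition} $(f,g)\le B\|\nabla g\|$ for all local $g$, then $\bE_\mu(\int_0^Tf(\xi(s))ds)^2\le CB^2T$.
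\end{enumerate}
We denote by $\cG_0$ the closure of $\{\nabla g: g\in\Dom L\}$ in $\cG$.

With $\bxi_x:=\xi_x-\rho$, $v:=(1-\rho)m$ and $h^0_{x,z}:=z\ind{x=0}$, the displacement of the tagged particle is
\begin{align}
\label{drift}
X(t)-vt=M^{h^0}(t)+\int_0^tV(\xi(s))ds,\qquad V:=-\sum_zzp(z)\bxi_z .
\end{align}

The question of its fluctuations goes back to Spitzer \cite{spitzer}. The law of large numbers is due to Saada \cite{saada}. Under $\bP_\mu$ the invariance principle was proved by Kipnis and Varadhan \cite{kv} for symmetric $p$, by Varadhan \cite{varadhan} for $m=0$, and by Sethuraman, Varadhan and Yau \cite{svy} for $m\neq0$, $d\ge3$. The last two papers introduced the strong and the graded sector conditions. The nearest neighbour case in $d=1$, where particles keep their order, was treated by other means in \cite{arratia} and \cite{kipnis}.

This left the case $m\ne0$, $d\le2$. There $V$ violates the $H_{-1}$-condition, as one sees by testing against $\sum_xa(x)\bxi_x$ with $a$ of small Dirichlet energy and equal to $1$ near the origin. Sethuraman \cite{sethuraman} showed that the variance is nevertheless of diffusive order. To our knowledge the central limit theorem has remained open in this case. We also know of no limit theorem for almost every initial configuration for non-symmetric $p$ satisfying \eqref{irr}, in any dimension. General criteria such as \cite{dl} ask for a rate in the martingale approximation.

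For a single walk in a static doubly stochastic environment, Kozma and T\'oth \cite{kt} proved the central limit theorem under the $H_{-1}$-condition, using a relaxed sector condition. T\'oth \cite{toth} obtained the quenched version, under slightly stronger integrability, by combining a moment bound, harmonic coordinates and a spatial ergodic theorem. We follow the plan of \cite{toth}. The outcome is Theorem \ref{thm} below, which gives both the annealed and the quenched invariance principle under \eqref{irr} alone.

\section{Results}

Condition \eqref{irr} is in force throughout. Vector valued objects are treated coordinate by coordinate. We write $\|\cdot\|_q$ for the $\cL^q$ norm under $\mu$ or $\bP_\mu$, and $Z^*(T):=\sup_{t\le T}|Z(t)|$. We fix $\vareps:=1/10$.

Call a field \emph{affine} if $h_{x,z}=\alpha_{x,z}+\sum_{y\ne0}\beta_{x,z,y}\bxi_y$ with deterministic coefficients. For $\delta\in\{0,\vareps\}$ put
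\[
|h|_\delta^2:=\sum_{x,z}(1+|x|)^\delta\alpha_{x,z}^2+\sum_{x,z,y}(1+|x|+|y|)^\delta\beta_{x,z,y}^2 .
\]
Call an affine field $k$ \emph{neutral} if $k_{x,z}$ vanishes when $0\in\{x,x+z\}$ and never depends on $\xi_x$ or $\xi_{x+z}$. For such $k$, with $|k|_0<\infty$, define
\[
\dv k:=\sum_{x,z}p(z)(\xi_x-\xi_{x+z})k_{x,z},\qquad
\wh M^{k}(t):=M^k(t)+\int_0^t\dv k(\xi(s))ds .
\]
Here $\dv k$ is a polynomial of degree at most two, with $\|\dv k\|_2\le C|k|_0$. The process $\wh M^k$ counts the jumps $(x,z)$ with weight $k_{x,z}$ and compensates them at rate $p(z)\xi_{x+z}(1-\xi_x)$. By (S2) it is therefore a \emph{backward martingale}: read backwards from any time $T$, its increments form the martingale $M^{k^*}$ of the $p^*$-process, where $k^*_{x+z,-z}:=k_{x,z}$.

The random centring is the following function of the initial configuration:
\[
G(t):=-\frac1\rho\sum_{0<x\le\rho mt}(\eta_x(0)-\rho)\quad\text{if }d=1,\qquad G(t):=0\quad\text{if }d\ge2 .
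\]

\begin{proposition}
\label{prop:tight}
There are $\R^d$-valued affine fields $h$ and $k$, with $k$ neutral, $|h|_\vareps+|k|_\vareps<\infty$ and $h+k-h^0\in\cG_0^d$, such that
\begin{align}
\label{dec}
X(t)-vt-G(t)=M^h(t)+\wh M^k(t)+D(t),\qquad \|D^*(T)\|_q\le C_qT^{2/5}
\end{align}
for all $q<\infty$ and $T\ge1$. In particular $\|X(t)-vt\|_q\le C_q\sqrt t$ for $t\ge1$.
\end{proposition}

From now on $h$ and $k$ are these fields. The next proposition replaces $\wh M^k$ by a forward martingale, and identifies the \emph{difference} between the errors made for two particles.

\begin{proposition}
\label{prop:harm}
There are $\theta\in\cG_0^d$ and a function $\Theta:\{0,1\}^{\Z^d}\times\Z^d\to\R^d$ with the following properties. Put $R^y:=\wh M^{k,y}-M^{k+\theta,y}$. For every $t$, $\bP_\mu$-a.s., for all $y\in\eta(0)$,
\begin{align}
\label{pair}
R^y(t)-R(t)=\Theta(\eta(0),y)-\Theta\bigl(\xi(t),X^y(t)-X(t)\bigr).
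\end{align}
Moreover, for $\nu$-almost all $\eta$,
\begin{align}
\label{sublin}
\lim_{r\to\infty}r^{-d-1}\sum_{|y|\le r}|\Theta(\eta,y)|=0 .
\end{align}
\end{proposition}

With $H:=h+k+\theta$, the decomposition \eqref{dec} becomes
\begin{align}
\label{dec2}
X(t)-vt-G(t)=M^H(t)+R(t)+D(t).
\end{align}

\begin{proposition}
\label{prop:mart}
The matrix
\begin{align}
\label{cov}
\Sigma:=\int\sum_{x,z}c_{x,z}\,H_{x,z}\otimes H_{x,z}\,d\mu
\end{align}
is positive definite. For $\mu$-almost all $\eta$, under $\bP_\eta$, the process $t\mapsto T^{-1/2}M^H(Tt)$ converges in law, as $T\to\infty$, to Brownian motion with covariance $\Sigma$.
\end{proposition}

\begin{proposition}
\label{prop:error}
For $\mu$-almost all $\eta$ and every $\delta>0$,
\[
\lim_{T\to\infty}\bP_\eta\bigl(R^*(T)>\delta\sqrt T\bigr)=0 .
\]
\end{proposition}

These combine into our main result. Convergence of processes is meant in the Skorokhod topology.

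\begin{theorem}
\label{thm}
Let $d\ge1$ and $\rho\in(0,1)$, and assume \eqref{irr}. Let $\Sigma$ be the positive definite matrix \eqref{cov}.
\\
(i) For $\mu$-almost all $\eta$, under $\bP_\eta$, the process
\[
t\mapsto T^{-1/2}\bigl(X(Tt)-vTt-G(Tt)\bigr)
\]
converges in law, as $T\to\infty$, to Brownian motion with covariance $\Sigma$.
\\
(ii) Under $\bP_\mu$ the process $t\mapsto T^{-1/2}(X(Tt)-vTt)$ converges in law to Brownian motion with covariance
\[
\Sigma\quad\text{if }d\ge2,\qquad\qquad\Sigma+(1-\rho)|m|\quad\text{if }d=1 .
\]
All moments of $t^{-1/2}(X(t)-vt)$ converge as well.
\end{theorem}

Indeed, $D^*(T)=o(\sqrt T)$ almost surely, by Borel--Cantelli along powers of $2$. So (i) follows from \eqref{dec2} and Propositions \ref{prop:mart} and \ref{prop:error}. In $d=1$ the rescaled $G$ converges to Brownian motion of variance $(1-\rho)m$, by Donsker's theorem. As $G$ is a function of $\eta(0)$, (i) makes the two limits independent. This gives (ii), the moments being controlled by Proposition \ref{prop:tight}.

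\medskip
\noindent
{\bf Remarks:}
\begin{enumerate}[$\circ$]
\item
For $d=1$ and $m\neq0$ the centring $G$ cannot be omitted from (i), by the law of the iterated logarithm. Its variance $(1-\rho)|m|$ is the entire limiting variance in the nearest neighbour case \cite{kipnis}. In that case it is known that current fluctuations come from the initial configuration \cite{ff}. The extra term $\Sigma>0$ is the effect of overtaking.
\item
The proof gives no rate of convergence, and $\Sigma$ is not explicit.
\end{enumerate}

\noindent
The ingredients, old and new, are as follows.
\begin{enumerate}[$\circ$]
\item
Proposition \ref{prop:tight} uses the fact that density fluctuations pass the tagged particle with relative velocity $-\rho m$. The same effect underlies the resolvent bounds of \cite{bernardin} and \cite{sethuraman}. We turn it into a pathwise decomposition, of the forward--backward type introduced in \cite{lz}.
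\item
The main new step is in Proposition \ref{prop:error}, and it takes the place of the sector condition. By \eqref{bij}, \eqref{pair} and \eqref{sublin}, most particles in a box of diffusive size have nearly the same error $R^y$. But $R^y$ is the difference of a backward and a forward martingale, and those of distinct particles are nearly orthogonal. So the average error is small, and hence so is the common value. Spatial ergodicity was used to handle time dependent incompressible flows, in a different way, in \cite{loy}.
\item
The comparison just described works when the tagged particle sees a good environment. Lemma \ref{lem:gap} bridges the remaining times, and this yields the almost sure statement.
\end{enumerate}

\section{Proofs}

Constants $c,C$ may depend on $d$, $p$, $\rho$ and on the moment exponent $q$, and may change from line to line.

\subsection{Tightness: Proof of Proposition \ref{prop:tight}}

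We begin with some moment bounds. Polynomials of degree at most two in the variables $\bxi_x$ satisfy $\|\cdot\|_q\le C\|\cdot\|_2$, by hypercontractivity \cite[Chapter 10]{od}. Hence Minkowski's inequality gives, for any affine field $f$,
\begin{align}
\label{m1}
\|\Gamma_f\|_q\le C|f|_0^2,\qquad
\Bigl\|\sum_{x,z}(1+|x|)^\vareps c_{x,z}f_{x,z}^2\Bigr\|_q\le C|f|_\vareps^2 .
\end{align}
Burkholder's inequality \cite{burkholder} states that $\bE (M^*)^q\le C\bE(\langle M\rangle^{q/2}+\sum|\Delta M|^q)$ for $q\ge2$. Since $\sum c_{x,z}|f_{x,z}|^q\le C\Gamma_f^{q/2}$, it gives for $T\ge1$
\begin{align}
\label{m2}
\bE_\eta\bigl((M^f)^*(T)^q\bigr)\le CT^{q/2}\,\frac1T\int_0^T\bE_\eta\bigl(\Gamma_f(\xi(s))^{q/2}\bigr)ds .
\end{align}
Applying this to the reversed process too, we get
\begin{align}
\label{m3}
\|(M^f)^*(T)\|_q\le C\sqrt T\,|f|_0,\qquad
\Bigl\|\int_0^T\dv f(\xi(s))ds\Bigr\|_q\le C\sqrt T\,|f|_0 ,
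\end{align}
where $f$ is neutral in the second bound. The same proof allows the coefficients of $f$ to be deterministic functions of time, with $\sup_s|f_s|_0$ on the right.

Let the \emph{punctured graph} have vertex set $\Z^d\setminus\{0\}$ and edges $\{x,x+z\}$, $z\in\cE$. Two points $z,z'\in\cE$ with $z'\ne\pm z$ are joined in it through $z+z'$. By \eqref{irr}, $z$ and $-z$ are then joined through a third element of $\cE$. So any $u,u'\neq0$ are joined by a path of length at most $C|u-u'|$. Consequently,
\begin{align}
\label{transp}
\begin{array}{c}
\text{the transposition of $u,u'\ne0$ is a product of at most $C|u-u'|$}\\
\text{transpositions along edges of the punctured graph.}
\end{array}
\end{align}

For $j\in\{1,2\}$ call $\mathbf x\in(\Z^d)^j$ \emph{admissible} if its entries are distinct and non-zero. In that case let $\bxi_{\mathbf x}$ be the product of the $\bxi_{x_i}$. A \emph{flow} is an antisymmetric function $F$ on the nearest neighbour edges of $\Z^{jd}$. Its divergence is $\psi(\mathbf x)=\sum_{\mathbf x'}F(\mathbf x,\mathbf x')$, and we put $|F|_\delta^2:=\sum(1+|\mathbf x|)^\delta F(\mathbf x,\mathbf x')^2$.

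\begin{lemma}
\label{lem:flow}
Let $\delta\in\{0,\vareps\}$ and $|F|_\delta<\infty$, and suppose the divergence $\psi$ of $F$ is supported on admissible points. Then $\sum_{\mathbf x}\psi(\mathbf x)\bxi_{\mathbf x}=\dv f$ for a neutral field $f$, depending linearly on $F$, with $|f|_\delta\le C|F|_\delta$.
\end{lemma}

\begin{proof}
Assign to each $\mathbf x$ an admissible $\Phi(\mathbf x)$ within distance $2$, with $\Phi(\mathbf x)=\mathbf x$ if $\mathbf x$ is admissible. Then
\[
\sum_{\mathbf x}\psi(\mathbf x)\bxi_{\mathbf x}=\frac12\sum_{\mathbf x,\mathbf x'}F(\mathbf x,\mathbf x')\bigl(\bxi_{\Phi(\mathbf x)}-\bxi_{\Phi(\mathbf x')}\bigr).
\]
By \eqref{transp}, for neighbours $\mathbf x,\mathbf x'$ a bounded number of edge transpositions carries $\Phi(\mathbf x)$ to $\Phi(\mathbf x')$. Each of them either leaves the monomial unchanged or moves one of its sites. So the last bracket is a sum of boundedly many terms $\pm(\xi_x-\xi_{x+z})$ if $j=1$, or $\pm(\xi_x-\xi_{x+z})\bxi_y$ if $j=2$. In these terms $p(z)>0$, and the sites $x,x+z,y$ are distinct, non-zero, and within bounded distance of the entries of $\mathbf x$. Each such term arises from boundedly many edges. Collecting coefficients defines $f$.
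\end{proof}

In particular the lemma applies to every finitely supported $\psi$ on admissible points whose sum is zero. If $m=0$ this gives $V=\dv k$, and Proposition \ref{prop:tight} holds with $h=h^0-k$ and $D=0$. For the rest of this subsection $m\ne0$.

Let $a:\Z^d\to\R$ vanish on $\{|x|\le3r_0\}$, and suppose that the differences $\nabla_za(x):=a(x+z)-a(x)$ are square summable. Write $Y[b]:=\sum_yb(y)\bxi_y$ and define
\begin{align*}
Aa&:=\sum_zp(z)\bigl((1-\rho)\nabla_za+\nabla_{-z}a\bigr),\\
Q[a]&:=\sum_{x,z}p(z)\bigl(\nabla_za(x)\,\bxi_{x+z}+\nabla_{-z}a(x)\,\bxi_z\bigr)\bxi_x,\\
\gamma[a]_{x,z}&:=\nabla_za(x)\quad(x\ne0),\qquad\gamma[a]_{0,z}:=Y[\nabla_{-z}a],\\
U[a](t)&:=\int_0^t\bigl(Y[Aa]-Q[a]\bigr)(\xi(s))\,ds+M^{\gamma[a]}(t).
\end{align*}
The operator $A$ generates a random walk with mean velocity $-\rho m$.

If $a$ is finitely supported then $\nabla Y[a]=\gamma[a]$. Insert
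\[
\xi_x(1-\xi_{x'})=\rho(1-\rho)+(1-\rho)\bxi_x-\rho\bxi_{x'}-\bxi_x\bxi_{x'}
\]
and $1-\xi_z=1-\rho-\bxi_z$ into $LY[a]=\sum c_{x,z}\gamma[a]_{x,z}$. For finitely supported $a$ this gives
\begin{align}
\label{LY}
LY[a]=Y[Aa]-Q[a],\qquad U[a](t)=Y[a](\xi(t))-Y[a](\xi(0)).
\end{align}

We shall find a function $a$, not finitely supported, such that:
\begin{enumerate}[(a)]
\item $Aa$ is finitely supported and $\sum_xAa(x)=-1$;
\item $Q[a]=\dv k'$ with $k'$ neutral, $|k'|_\vareps+|\gamma[a]|_\vareps<\infty$, and $\gamma[a]\in\cG_0$;
\item $\|mU[a](t)-G(t)\|_q\le Ct^{3/8}$ for $t\ge1$ and every $q<\infty$.
\end{enumerate}
This suffices. By (a) the coefficients of $V-mY[Aa]$ sum to zero. So by (b) and Lemma \ref{lem:flow},
\[
V-m\bigl(Y[Aa]-Q[a]\bigr)=\dv k,\qquad|k|_\vareps<\infty .
\]
Then \eqref{drift} becomes \eqref{dec}, with $h=h^0-k-m\gamma[a]$ and $D=mU[a]-G$. The oscillation of $D$ on a unit time interval has bounded moments of all orders. Hence (c) and a union bound over integer times give $\|D^*(T)\|_q\le CT^{3/8+1/q}$, and we may take $q\ge40$. Note that (c) needs proof only for large $t$.

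\medskip
\noindent\emph{The case $d\ge2$.}
Let $a^\circ(x)$ be the expected time spent at the origin by the $A$-walk started at $x$, so that $Aa^\circ=-\ind{x=0}$. We claim that for $r\ge1$ and $z\in\cE$
\begin{align}
\label{green}
\sum_{r\le|x|<2r}a^\circ(x)^2\le Cr^{1/2},\qquad\sum_{r\le|x|<2r}\bigl(\nabla_za^\circ(x)\bigr)^2\le Cr^{-1/2}.
\end{align}
The walk has non-zero velocity, so for these $x$ the times outside an interval $[r/C,Cr]$ contribute $O(e^{-cr})$. The symbol $\sigma$ of $A$ satisfies $\mathrm{Re}\,\sigma(\kappa)\le-c|\kappa|^2$ and $|\sigma(\kappa)|\ge c|m\cdot\kappa|$ on $[-\pi,\pi]^d$. So the Fourier transform of the contribution of $[r/C,Cr]$ is bounded by
\[
Ce^{-cr|\kappa|^2}\min(r,|m\cdot\kappa|^{-1}).
\]
The square of this has integral at most $Cr\cdot r^{-(d-1)/2}$, and an extra factor $|\kappa|^2$ gains $1/r$. Plancherel's identity gives \eqref{green}.

Put $a:=a^\circ\ind{|x|>3r_0}$. Then (a) holds, since $A$ maps finitely supported functions to functions of sum zero. Also $|\gamma[a]|_\vareps<\infty$, by \eqref{green}.

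To treat $Q[a]$, let $g$ be supported in $\{|x|\le2r\}$ and let $\psi(x,x')$ be $g(x)\ind{x'=x+z}$ or $g(x)\ind{x'=z}$. The Green function of simple random walk on $\Z^{2d}$ is $O(|\mathbf x|^{2-2d})$, and its gradient is $O(|\mathbf x|^{1-2d})$. Taking the gradient of the potential of $\psi$, we obtain a flow $F$ with divergence $\psi$ and
\[
|F|_0^2\le C\sum_{x,x'}\frac{|g(x)g(x')|}{(1+|x-x'|)^{2d-2}}\le C\log(2r)\,\|g\|_{\ell^2}^2 .
\]
For $|\mathbf x|\ge Cr$ we also have $|F(\mathbf x,\cdot)|\le Cr^{d/2}\|g\|_{\ell^2}|\mathbf x|^{1-2d}$. Therefore
\begin{align}
\label{quad}
|F|_\vareps\le Cr^{\vareps}\|g\|_{\ell^2}.
\end{align}
Apply this to the dyadic pieces of $\nabla_{\pm z}a$. By \eqref{green} the resulting bounds $Cr^{\vareps-1/4}$ are summable. Lemma \ref{lem:flow} now gives $Q[a]=\dv k'$ with $|k'|_\vareps<\infty$.

Let $\omega$ be smooth, with $\omega=0$ on $\{|x|\le1\}$ and $\omega=1$ on $\{|x|\ge2\}$. Put $b(x):=a(x)\omega(x/t)$. For large $t$, \eqref{green} and (a) yield
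\[
\|a-b\|_{\ell^2}\le Ct^{1/4},\qquad\|Ab\|_{\ell^2}\le Ct^{-3/4},\qquad|\gamma[b]|_0\le Ct^{-1/4}.
\]
By \eqref{quad}, $Q[b]=\dv f$ with $|f|_0\le Ct^{\vareps-1/4}$. Since $a-b$ is finitely supported, the bound on $\gamma[b]$ shows that $\gamma[a]\in\cG_0$. This completes (b). Finally, use \eqref{LY} for $a-b$ and \eqref{m3} for $b$ to get $\|U[a](t)\|_q\le Ct^{1/4+\vareps}$. This is (c).

\medskip
\noindent\emph{The case $d=1$.}
Put $a:=(\rho m)^{-1}\ind{x>3r_0}$. Then $\nabla_za$ is finitely supported with sum $z/(\rho m)$. This gives (a). It also shows that the finitely many coefficients of $Q[a]$ sum to zero, so Lemma \ref{lem:flow} applies to $Q[a]$.

Fix a large $t$ and let $\ell:=t^{3/4}$. Take $\omega$ smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
b_s(x):=\frac1{\rho m}\,\omega\Bigl(\frac{x-\rho m(t-s)}{\ell}\Bigr),\qquad0\le s\le t .
\]
Then $a-b_s$ is finitely supported and $|\gamma[b_s]|_0\le C\ell^{-1/2}$. Letting $t\to\infty$ shows $\gamma[a]\in\cG_0$, so (b) holds.

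The time dependent form of \eqref{LY}, applied to $a-b_s$, reads
\begin{align*}
U[a](t)={}&Y[a-b_t](\xi(t))-Y[a-b_0](\xi(0))+N(t)\\
&+\int_0^t\bigl(Y[Ab_s+\partial_sb_s]-Q[b_s]\bigr)(\xi(s))\,ds ,
\end{align*}
where $N$ is the martingale of the time dependent field $\gamma[b_s]$. We estimate the terms in $\cL^q$.
\begin{enumerate}[$\circ$]
\item
The first term is $O(\ell^{1/2})$. The second, with its sign, is $G(t)/m+O(\ell^{1/2})$.
\item
By \eqref{m3}, $N(t)=O((t/\ell)^{1/2})$.
\item
The first order terms in $Ab_s+\partial_sb_s$ cancel. So this function is $O(\ell^{-2})$, supported on $O(\ell)$ sites, and it contributes $O(t\ell^{-3/2})$.
\item
Let $I:=\lfloor\sqrt t\rfloor$. In the definition of $Q[b_s]$ replace the factor $\bxi_{x+z}$ by $I^{-1}\sum_{i=1}^I\bxi_{x+i}$, and the factor $\bxi_z$ by $I^{-1}\sum_{i=1}^I\bxi_{-i}$. The new polynomial has norm $O((I\ell)^{-1/2})$, by orthogonality. The change in the coefficients is the divergence of a flow in $\Z^2$ which, for each $x$, carries $O(1/\ell)$ along $O(I)$ edges of the line $\{x\}\times\Z$. Only $O(\ell)$ values of $x$ occur, so $|F|_0^2\le CI/\ell$. By Lemma \ref{lem:flow} and \eqref{m3}, $Q[b_s]$ contributes $O(t(I\ell)^{-1/2}+(tI/\ell)^{1/2})$.
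\end{enumerate}
All the errors are $O(t^{3/8})$, which proves (c).
\qed

\subsection{Moving the tag}

The next lemma bounds the cost of passing the tag from one particle to another. It is a version of the moving particle argument of \cite{quastel}. For $g\in\Dom L$ and $e\in\R^d$ consider
\[
\phi(\eta,x):=e\cdot x+g(\tau_x\eta),\qquad x\in\eta,
\]
a function of the configuration and of the position of the tag. Its increments under the jumps are given by the field $e\cdot h^0+\nabla g$. Let $B:=\|e\cdot h^0+\nabla g\|$.

To extend $g$ to configurations with an empty origin, let $\pi(\eta)$ be the first occupied site among $0,e_1,2e_1,\dots$, and put $\tilde g(\eta):=g(\tau_{\pi(\eta)}\eta)$. As $\pi$ has geometric tails, $\tilde g\in\cL^1(\nu)$.

\begin{lemma}
\label{lem:move}
(i) For $u,u'\ne0$ we have $\|g(\xi^{u,u'})-g(\xi)\|_2\le C|u-u'|B$.
\\
(ii) For every unit coordinate vector $u$,
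\[
\int\bigl|e\cdot(u+\pi(\tau_u\eta)-\pi(\eta))+\tilde g(\tau_u\eta)-\tilde g(\eta)\bigr|\,d\nu\le CB .
\]
\end{lemma}

\begin{proof}
We use two kinds of moves, described relative to the tag. Both preserve the law $\mu$ of the environment. The \emph{cost} of a move is the norm of the resulting increment of $\phi$.

The first move exchanges the values at the ends of an edge of the punctured graph. It does nothing, or it is a jump of the dynamics, or it is the inverse of one. So its $\cL^2$ cost is at most $CB$. By \eqref{transp}, (i) follows.

The second move exchanges the tagged particle with the content of a site $z\in\cE$. On $\{\xi_z=0\}$ it is again a jump or the inverse of one, with $\cL^2$ cost at most $CB$. On $\{\xi_z=1\}$, let $j\ge1$ be least such that $w=(r_0+j)e_1$ is empty. The move can then be made in three steps: exchange $z$ and $w$, move the tag to the now empty site $z$, and exchange the vacated site with $w$. For fixed $j$ this has $\cL^2$ cost at most $CjB$. The value $j$ occurs with probability at most $\rho^{j-1}$. By H\"older's inequality the $\cL^{3/2}$ cost of the second move is at most
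\[
CB+CB\sum_{j\ge1}j\rho^{(j-1)/6}\le CB .
\]

Now join $0$ to $y$ by a self-avoiding path of at most $C|y|$ steps from $\cE$. Carry the tag along it by moves of the second kind. Then carry the original content of $y$ back to $0$ by moves of the first kind. If $\xi_y=1$ this restores the configuration and leaves the tag at $y$. Hence
\[
\bigl\|\xi_y\,(\phi(\xi,y)-\phi(\xi,0))\bigr\|_{3/2}\le C|y|B .
\]
The integrand in (ii) is $|\phi(\eta,u+\pi(\tau_u\eta))-\phi(\eta,\pi(\eta))|$. Split according to the values of $\pi(\eta)$ and $\pi(\tau_u\eta)$, and use H\"older's inequality and the geometric tails once more.
\end{proof}

\subsection{Harmonic coordinates: Proof of Proposition \ref{prop:harm}}

Let $f:=\dv k$ and $u_\lambda:=(\lambda-L)^{-1}f$, for $0<\lambda\le1$. By (S1) and \eqref{m3},
\[
\lambda\|u_\lambda\|_2^2+\tfrac12\|\nabla u_\lambda\|^2=(f,u_\lambda)
=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\,\bE_\mu\Bigl(\int_0^tf(\xi(s))ds\Bigr)^2dt\le C .
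\]
So $Lu_\lambda\to-f$ in $\cL^2(\mu)$ as $\lambda\to0$, and $\nabla u_\lambda$ is bounded in $\cG$. By weak compactness and Mazur's lemma there are convex combinations $g_j$ of the $u_\lambda$ such that
\[
Lg_j\to-f\ \text{ in }\cL^2(\mu),\qquad\nabla g_j\to\theta\ \text{ in }\cG ,
\]
for some $\theta\in\cG_0$. By (S1), for every particle $y$,
\begin{align}
\label{Rlim}
R^y(t)=\int_0^tf(\xi^y(s))ds-M^{\theta,y}(t)=\lim_{j\to\infty}\bigl(g_j(\xi^y(0))-g_j(\xi^y(t))\bigr)
\end{align}
in $\cL^2$. By Lemma \ref{lem:move}(ii), with $e=0$, the limit
\[
\Theta(\eta,y):=\lim_{j\to\infty}\Theta_j(\eta,y),\qquad\Theta_j(\eta,y):=\tilde g_j(\tau_y\eta)-\tilde g_j(\eta),
\]
exists in $\cL^1(\nu)$ for every $y$. Subtracting two instances of \eqref{Rlim} gives \eqref{pair}.

The statement \eqref{sublin} is an $\cL^1$ version of the ergodic lemma for cocycles in \cite{toth}. Here is a proof. For $\psi$ on $\Z^d$ let $|\nabla\psi|(x)$ be the sum of $|\psi(x')-\psi(x)|$ over the neighbours $x'$ of $x$. Joining $0$ to each $y$ by a lattice path close to the straight segment, we get
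\[
\sum_{|y|\le r}|\psi(y)-\psi(0)|\le Cr^d\sum_{|x|\le r}\frac{|\nabla\psi|(x)}{(1+|x|)^{d-1}}
\le Cr^{d+1}\sup_{s\ge1}s^{-d}\sum_{|x|\le s}|\nabla\psi|(x).
\]
Take $\psi=(\Theta-\Theta_j)(\eta,\cdot)$. Its gradient is stationary and tends to $0$ in $\cL^1(\nu)$. By Wiener's maximal inequality \cite{krengel} the supremum tends to $0$ in probability as $j\to\infty$. Each $\Theta_j$ satisfies \eqref{sublin}, by the ergodic theorem for $|\tilde g_j|$. Hence so does $\Theta$.
\qed

\subsection{Martingale CLT: Proof of Proposition \ref{prop:mart}}

By the ergodic theorem, $\bP_\mu$-a.s., $t^{-1}\langle M^H\rangle(t)\to\Sigma$. Likewise the time average of $\sum c_{x,z}|H_{x,z}|^2\ind{|H_{x,z}|>j}$ converges to its mean, which vanishes as $j\to\infty$. For $\mu$-almost all $\eta$ both statements hold $\bP_\eta$-a.s. They give the convergence of the brackets and the conditional Lindeberg condition, so the martingale invariance principle \cite{helland} applies under $\bP_\eta$.

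The expression inside the absolute value in Lemma \ref{lem:move}(ii) has $\nu$-mean $e\cdot u$. Hence $|e|\le C\|e\cdot h^0+\nabla g\|$ for all $g\in\Dom L$. Since $H-h^0\in\cG_0^d$, we conclude that
\[
e\cdot\Sigma e=\|e\cdot H\|^2\ge c|e|^2 .
\]
\qed

\subsection{Asymptotically vanishing corrector: Proof of Proposition \ref{prop:error}}

For an integer $K\ge16$ and for $T\ge1$ put
\[
n:=K\sqrt T,\qquad\Lambda:=\{x\in\Z^d:|x|\le n\}.
\]
Backward martingales are not directly accessible under $\bP_\eta$. The first lemma controls a large family of them with an annealed error small enough for Borel--Cantelli.

\begin{lemma}
\label{lem:cloud}
There are $c>0$ and $C_0<\infty$, independent of $K$, with the following property. Let $w\in\Z^d$ and $\cC_w:=\{y\in\eta(0):X^y(T)\in w+\Lambda\}$. With $\bP_\nu$-probability at least $1-C_KT^{-c}$,
\begin{gather}
\label{c1}
\bigl||\cC_w|-\rho|\Lambda|\bigr|\le T^{-c}|\Lambda|,\qquad
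\sup_{t\le T}\Bigl|\sum_{y\in\cC_w}\wh M^{k,y}(t)\Bigr|\le T^{1/2-c}|\Lambda|,\\
\label{c2}
\sum_{y\in\cC_w}(\wh M^{k,y})^*(T)^2\le C_0T|\Lambda| .
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{bij}, $|\cC_w|$ is binomial, which gives the first bound. For the others reverse time and translate. It is then enough to prove the same bounds for scalar forward martingales $M^y:=M^{f,y}$, with $y\in\eta(0)\cap\Lambda$, where $f$ is affine and $|f|_\vareps<\infty$. All sums over $y$ below run over this set.

\smallskip
\noindent\emph{Near orthogonality.}
The particles occupy distinct sites, so for every $u$ and $s$
\[
\sum_y(1+|u-X^y(s)|)^{-\vareps}\le C|\Lambda|^{1-\vareps/d}.
\]
Let $\Gamma'$ be the weighted sum in \eqref{m1}. Apply Cauchy--Schwarz, with these weights, to the coefficient of each $dJ_{u,z}$. For predictable $Z^y$ we obtain
\begin{align}
\label{orth}
\bE_\nu\Bigl(\sum_y\int_0^TZ^y\,dM^y\Bigr)^2\le C|\Lambda|^{1-\vareps/d}\,\bE_\nu\sum_y\int_0^TZ^y(s)^2\,\Gamma'(\xi^y(s))\,ds .
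\end{align}
For $Z^y=1$ the right side is at most $C|\Lambda|^2T^{1-\vareps/2}$. Doob's inequality gives the second bound in \eqref{c1}.

\smallskip
\noindent\emph{Quadratic variation.}
We claim that
\begin{align}
\label{qv}
\bigl\|T^{-1}[M^f](T)-\|f\|^2\bigr\|_2\le CT^{-c}.
\end{align}
The martingale $[M^f]-\langle M^f\rangle$ has $\cL^2$ norm $O(\sqrt T)$, by \eqref{m1}. So we need only consider the time average of $\Gamma_f$. Truncating the coefficients of $f$, we find a centred function $\psi$ of the variables in $S:=\{0<|x|\le r\}$ such that
\[
\bigl\|\Gamma_f-\|f\|^2-\psi\bigr\|_2\le Cr^{-\vareps/2}.
\]
For $1\le j\le r$ let $\psi_j$ be $\psi$ composed with the exchange of the blocks $S$ and $S+3rje_1$. The $\psi_j$ are independent, so their average has norm $O(r^{-1/2})$. By Lemma \ref{lem:move}(i), $(\psi-\psi_j,g)\le Cr^{d+2}\|\nabla g\|$. By (S3) the left side of \eqref{qv} is therefore at most
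\[
C\bigl(r^{-\vareps/2}+r^{d+2}T^{-1/2}\bigr).
\]
Choosing $r$ to be a small power of $T$ proves \eqref{qv}.

\smallskip
\noindent\emph{Maxima.}
We use the pathwise Doob inequality of \cite{abpst}, whose proof we recall. Let $\bar M$ be the running maximum of a martingale $M$ with $M(0)=0$. Integration by parts gives $\int\bar M_-dM\le M\bar M-\bar M^2/2$. Together with $(2M-\bar M)^2\ge0$ this yields
\[
\bar M^2\le4M^2-4\int\bar M_-\,dM=4[M]+\int(8M_--4\bar M_-)\,dM .
\]
Applying this to $\pm M^y$ and adding, we get
\[
(M^y)^*(T)^2\le8[M^y](T)+\int_0^TZ^y\,dM^y,
\]
with $Z^y$ predictable and $|Z^y|\le24(M^y)^*(T)$. Sum over $y$. By \eqref{qv} and Markov's inequality,
\[
\sum_y[M^y](T)\le(\|f\|^2+1)T|\Lambda|
\]
outside an event of probability $CT^{-c}$. By \eqref{orth}, \eqref{m1} and \eqref{m3}, the sum of the stochastic integrals has second moment at most $C|\Lambda|^2T^{2-\vareps/2}$. This proves \eqref{c2}.
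\end{proof}

The second lemma says that $R$ moves little between visits of the environment to a fixed set. Let $\mu(\Omega')>0$. Call an integer $j\ge0$ a \emph{visit} if $\xi(j)\in\Omega'$, and let $j^+$ be the next visit. It is finite by Poincar\'e recurrence.

\begin{lemma}
\label{lem:gap}
$\bP_\mu$-almost surely, as $T\to\infty$,
\[
\max_{\text{visits }j\le T}\ \sup_{j\le s\le j^+}|R(s)-R(j)|=o(\sqrt T).
\]
\end{lemma}

\begin{proof}
The sequence $Z_j:=\ind{\xi(j)\in\Omega'}\sup_{j\le s\le j^+}|R(s)-R(j)|^2$ is stationary. It suffices to show that it is integrable, for then $Z_j/j\to0$ a.s. For $f\in\cG$, Doob's inequality and Kac's formula give
\[
\bE_\mu\bigl(\ind{\xi(0)\in\Omega'}(M^f)^*(0^+)^2\bigr)\le4\,\bE_\mu\Bigl(\ind{\xi(0)\in\Omega'}\int_0^{0^+}\Gamma_f(\xi(s))ds\Bigr)\le4\|f\|^2 .
\]
This handles $M^{k+\theta}$. For each $i$, the event $\{\xi(0)\in\Omega',\,0^+=i\}$ is invariant under reversal of $[0,i]$. So the same estimate for the $p^*$-process, with $f=k^*$, handles $\wh M^k$.
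\end{proof}

We now prove Proposition \ref{prop:error}. Since $R^*$ is increasing, we may let $T$ run through powers of $2$. Fix $0<\delta<\rho/3$. We say that an event is \emph{likely} if its $\bP_\eta$-probability tends to $1$ as $T\to\infty$, for $\mu$-almost all $\eta$. Any event whose $\bP_\nu$-probability of failure is summable in $T$ is likely. Below, the constants $C$ do not depend on $K$ or $\delta$.

\medskip
\noindent\emph{Step 1: Most particles of $\Lambda$ travel together.}
Let $G^y$ and $D^y$ be the terms of \eqref{dec} for the particle $y$. The difference $G^y(t)-G(t)$ is a sum of at most $2|y|$ bounded terms. Apart from the sites $0$ and $y$, these are independent and centred. So for large $q$
\[
\|(D^y+G^y-G)^*(T)\|_q\le C\bigl(T^{2/5}+|y|^{1/2}T^{1/q}\bigr)\le C(\sqrt T+|y|)^{4/5}.
\]
Apply Markov's inequality at the level $\sqrt T+|y|/K$ and sum over $y\in\Z^d$. It follows that the following event is likely: for all particles $y$ and all $t\le T$,
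\begin{align}
\label{all}
\bigl|X^y(t)-y-vt-G(t)-M^{h,y}(t)-\wh M^{k,y}(t)\bigr|\le2\sqrt T+\tfrac14\dist(y,\Lambda).
\end{align}

It is also likely that \eqref{c1} and \eqref{c2} hold for all $w\in\lfloor\sqrt T\rfloor\Z^d$ with $|w-vT|\le\sqrt T\log T$. By the law of the iterated logarithm, for large $T$ one of these points satisfies $|w-vT-G(T)|\le\sqrt T$. Fix such a $w$ and set
\begin{gather*}
\cC^-:=\eta\cap\Lambda,\qquad\cC^+:=\cC_w,\\
\cC:=\bigl\{y\in\cC^-\cap\cC^+:\ (M^{h,y})^*(T)\le\sqrt{KT},\ (\wh M^{k,y})^*(T)\le\sqrt{KT}\bigr\}.
\end{gather*}
By \eqref{all},
\begin{align}
\label{stay}
|X^y(t)-vt-G(t)|\le2n\qquad\text{for }y\in\cC,\ t\le T .
\end{align}
We count the particles of $\cC^+\setminus\cC$ in three groups.
\begin{enumerate}[$\circ$]
\item
Those with $(\wh M^{k,y})^*(T)>\sqrt{KT}$. By \eqref{c2} there are at most $C_0|\Lambda|/K$ of them.
\item
Those with $(M^{h,y})^*(T)>\sqrt{KT}+\frac12\dist(y,\Lambda)$. Take $q=d+2$ in \eqref{m2}, and let $W(\eta)$ be the supremum over $T\ge1$ of the time average there. By \eqref{m1} and the maximal ergodic theorem for Markov semigroups \cite{krengel}, $W\in\cL^2(\mu)$. The quenched expected number of such particles is at most
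\[
CT^{q/2}\sum_{y\in\eta}W(\tau_y\eta)\bigl(\sqrt{KT}+\tfrac12\dist(y,\Lambda)\bigr)^{-q}.
\]
Sum over $|y|\le2n$ and then over dyadic shells, using the spatial ergodic theorem and $q>d$. For large $T$ the result is at most $C|\Lambda|/K$.
\item
The others. They started outside $\Lambda$. By \eqref{all} at $t=T$, they satisfy $\dist(y,\Lambda)\le20\sqrt{KT}$. There are at most $C|\Lambda|K^{-1/2}$ such sites.
\end{enumerate}
Both $|\cC^-|$ and $|\cC^+|$ equal $(\rho+o(1))|\Lambda|$, and $\cC$ is contained in both sets. Hence, with $\bP_\eta$-probability at least $1-CK^{-1/2}-o(1)$,
\begin{align}
\label{few}
|\cC^-\setminus\cC|+|\cC^+\setminus\cC|\le CK^{-1/2}|\Lambda| .
\end{align}

\medskip
\noindent\emph{Step 2: The average error is small.}
We show that for all large $K$, with $\bP_\eta$-probability at least $1-\delta-o(1)$,
\begin{align}
\label{avg}
\sup_{t\le T}\Bigl|\sum_{y\in\cC}R^y(t)\Bigr|\le\delta\sqrt T\,|\Lambda| .
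\end{align}
We compare $\cC$ with $\cC^+$ for the backward part of $R^y$, and with $\cC^-$ for the forward part. By \eqref{c1}, \eqref{c2}, \eqref{few} and Cauchy--Schwarz,
\[
\sup_{t\le T}\Bigl|\sum_{y\in\cC}\wh M^{k,y}(t)\Bigr|\le\bigl(T^{-c}+CK^{-1/4}\bigr)\sqrt T\,|\Lambda| .
\]

For the forward part write $k+\theta=f'+f''$. Here $f'$ is bounded and vanishes for all but finitely many $x$, and $\|f''\|$ is as small as we please. Put
\[
W''(\eta):=\sup_{T\ge1}\frac1T\int_0^T\bE_\eta\Gamma_{f''}(\xi(s))ds .
\]
The weak type maximal inequality gives $\int\sqrt{W''}\,d\mu\le C\|f''\|$. So by Doob's inequality and the spatial ergodic theorem, for large $T$,
\[
\bE_\eta\sum_{y\in\cC^-}(M^{f'',y})^*(T)\le C\sqrt T\sum_{y\in\cC^-}\sqrt{W''(\tau_y\eta)}\le C\|f''\|\sqrt T\,|\Lambda| .
\]
Each jump of the system affects only boundedly many of the martingales $M^{f',y}$. Hence
\[
\bE_\eta\sup_{t\le T}\Bigl|\sum_{y\in\cC^-}M^{f',y}(t)\Bigr|^2+\bE_\eta\sum_{y\in\cC^-}(M^{f',y})^*(T)^2\le C_{f'}T|\Lambda| .
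\]
By the first of these bounds, the sum over $\cC^-$ is $o(\sqrt T|\Lambda|)$ in probability. By the second and \eqref{few}, the sum over $\cC^-\setminus\cC$ is at most $C_{f',\delta}K^{-1/4}\sqrt T|\Lambda|$, outside an event of probability $\delta/4$. Choosing first $f'$ and then $K$, we obtain \eqref{avg}.

\medskip
\noindent\emph{Step 3: Back to the tagged particle.}
By Egorov's theorem, $\mu$-almost every $\eta$ lies in one of countably many sets $\Omega'$ on which \eqref{sublin} holds uniformly. Fix such a set, and let $\eta\in\Omega'$. Take $K$ large. Then, with $\bP_\eta$-probability at least $1-3\delta-o(1)$, the bounds \eqref{all}, \eqref{stay} and \eqref{avg} hold together with
\[
|\cC|\ge\frac\rho2|\Lambda|,\qquad(M^H)^*(T)\le\frac n2,\qquad
\max_{\text{visits }j\le T}\ \sup_{j\le s\le j^+}|R(s)-R(j)|\le\delta\sqrt T .
\]
These three come from \eqref{few}, Proposition \ref{prop:mart} and Lemma \ref{lem:gap}. We work on this event, with $T$ large.

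Let $j\le T$ be a visit such that
\begin{align}
\label{boot}
|X(j)-vj-G(j)|\le n .
\end{align}
By \eqref{stay}, at time $j$ the particles of $\cC$ occupy distinct sites within distance $3n$ of $X(j)$. Summing \eqref{pair} over $\cC$ gives
\[
|\cC|\,|R(j)|\le\Bigl|\sum_{y\in\cC}R^y(j)\Bigr|+\sum_{|y|\le n}|\Theta(\eta,y)|+\sum_{|y|\le3n}|\Theta(\xi(j),y)| .
\]
Both $\eta$ and $\xi(j)$ lie in $\Omega'$. So the last two sums are $o(n^{d+1})=o(\sqrt T|\Lambda|)$, uniformly in $j$. Thus \eqref{boot} implies
\begin{align}
\label{small}
|R(j)|\le\frac{3\delta}\rho\sqrt T\le\sqrt T .
\end{align}

Next suppose that \eqref{small} holds at a visit $j$, and that $j^+\le T$. Then $|R(j^+)|\le2\sqrt T$. By \eqref{dec2}, and by \eqref{all} with $y=0$,
\[
|X(j^+)-vj^+-G(j^+)|\le\frac n2+4\sqrt T\le n .
\]
So \eqref{boot} holds at $j^+$. Since $0$ is a visit at which \eqref{boot} holds, \eqref{small} follows by induction at every visit up to time $T$. Hence
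\[
\varlimsup_{T\to\infty}\bP_\eta\Bigl(R^*(T)>\frac{4\delta}\rho\sqrt T\Bigr)\le3\delta
\]
for $\mu$-almost all $\eta$. Letting $\delta\to0$ along a sequence finishes the proof.
\qed

\end{document}
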